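\documentclass{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\p}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\sg}{\sigma}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\title{Convergence in the classical limit for nonlocal minimal surfaces\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

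\begin{document}
\maketitle

\begin{abstract}
We study critical points of the fractional $s$-perimeter on a closed Riemannian manifold of any dimension $n$, as $s\to1$. Assuming only a bound on their normalised fractional perimeters, we prove that their boundaries satisfy uniform classical area bounds and subconverge to a stationary integral varifold, with convergence of the energies. This analogue of the compactness theorems of Allard and Hutchinson--Tonegawa solves a problem posed by Florit-Simon.

If moreover $n\ge3$, the Morse indices are bounded and the boundaries are $C^2$ outside sets of dimension at most $n-3$, then the limit is an embedded minimal hypersurface with the same index bound, smooth outside a set of dimension at most $n-8$. This was known for $n=3$. Consequently, the limits of the nonlocal min-max widths are attained by minimal hypersurfaces of optimal regularity for all $n\geq 3$. An example shows that the assumption on the singular sets cannot be dropped.
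\end{abstract}

\tableofcontents

\section{Introduction and main results}

Caselli, Florit-Simon and Serra \cite{CFS} used min-max methods to construct infinitely many $s$-minimal surfaces, that is, critical points of the fractional perimeter $\Per_s$ of \cite{CRS}, in any closed manifold. To turn these into classical minimal hypersurfaces one has to let $s\to1$. Florit-Simon did so in dimension three. We recall part of his result, writing $[\Sigma]$ for the varifold of a rectifiable set $\Sigma$. The constant $2/\pi$ is the one called $\gamma_n$ in \cite{F}.

\begin{theorem}[\textbf{Compactness in dimension three} {\cite[Theorem 1.4]{F}}]\label{thm:F}
Let $M^3$ be closed, let $s_i\to1^-$, and let $E_i\subset M$ be $s_i$-minimal sets with $C^2$ boundaries, Morse index at most $\p$, and $\sup_i(1-s_i)\Per_{s_i}(E_i)<\infty$. Along a subsequence, $[\partial E_i]$ converges to an integer combination $V$ of disjoint smooth minimal surfaces of total index at most $\p$, and $(1-s_i)\Per_{s_i}(E_i)\to\frac2\pi\|V\|(M)$.
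\end{theorem}

Two problems are left open in \cite[Section 2]{F}: the extension to $4\le n\le7$, and the convergence of critical points when nothing but the fractional perimeter bound is assumed. Our first result solves the second problem. It requires no stability, no regularity and no restriction on the dimension. Definitions are given in Section \ref{sec:setting}.

\begin{theorem}[\textbf{Compactness under an area bound}]\label{thm:A}
Let $M^n$ be a closed Riemannian manifold, $n\ge2$. Let $s_i\to1^-$, and let $E_i\subset M$ be $s_i$-minimal sets with
\[
\sup_i\,(1-s_i)\Per_{s_i}(E_i)<\infty .
\]
Then there is a stationary integral $(n-1)$-varifold $V$ such that, along a subsequence, $[\partial E_i]\to V$ as varifolds, $\partial E_i\to\spt V$ in the Hausdorff sense, and
\[
\lim_i\,(1-s_i)\Per_{s_i}(E_i)=\frac2\pi\lim_i\cH^{n-1}(\partial E_i)=\frac2\pi\|V\|(M).
\]
Moreover, $E_i$ converges in $L^1$ to a set $E_\infty$ of finite perimeter. Up to an $\cH^{n-1}$-null set, the multiplicity of $V$ is odd exactly on the reduced boundary $\partial^*E_\infty$.
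\end{theorem}

The varifolds $[\partial E_i]$ are well defined for large $i$ because of the following estimate, which is uniform in $s$.

\begin{theorem}[\textbf{Uniform area bounds}]\label{thm:area}
Given a closed manifold $M^n$ and $\Lambda>0$, there are $s_0<1$ and $c,C,r_1>0$ with the following property. If $s\in[s_0,1)$ and $E\subset M$ is $s$-minimal with $(1-s)\Per_s(E)\le\Lambda$, then $E$ has finite perimeter, $\cH^{n-1}(\partial E\setminus\partial^*E)=0$, and
\[
c\,r^{n-1}\le\cH^{n-1}(\partial E\cap B_r(p))\le C\,r^{n-1}\qquad\text{for all }p\in\partial E,\ r\le r_1 .
\]
\end{theorem}

With an index bound we obtain Theorem \ref{thm:F} in all dimensions, with the size of the singular set known from area-minimising hypersurfaces.

\begin{theorem}[\textbf{Optimal regularity of the limit}]\label{thm:B}
In Theorem \ref{thm:A}, suppose also that $n\ge3$, that the $E_i$ have Morse index at most $\p$, and that
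\begin{equation}\label{eq:small}
\cH^{n-2-s_i}(\sing\partial E_i)=0 ;
\end{equation}
this holds, for instance, if $\dim\sing\partial E_i\le n-3$. Then $V=\sum_{k=1}^m n_k[\Sigma_k]$, where the $n_k$ are positive integers and the $\Sigma_k$ are disjoint, compact, connected minimal hypersurfaces. They are smooth and embedded outside a closed set which is empty if $n\le7$, finite if $n=8$, and of Hausdorff dimension at most $n-8$ in general. Moreover,
\[
\sum_{k=1}^m\operatorname{index}(\reg\Sigma_k)\le\p .
\]
\end{theorem}

Let $l_s(\p,M)$ be the nonlocal min-max widths of \cite{F}, and let $l_1(\p,M)=\liminf_{s\to1}(1-s)l_s(\p,M)$. The latter satisfy a Weyl Law in every dimension \cite[Theorem 1.3]{F}, but they were shown there to be areas of minimal hypersurfaces only for $n=3$.

\begin{corollary}[\textbf{Attainability of the widths in every dimension}]\label{cor}
Let $M^n$ be closed, $n\ge3$, and $\p\ge1$. There are $\Sigma_k$ and $n_k$ as in Theorem \ref{thm:B}, with total index at most $\p$, such that $l_1(\p,M)=\frac2\pi\sum_k n_k\cH^{n-1}(\Sigma_k)$.
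\end{corollary}

One may ask whether Theorem \ref{thm:B}, like Theorem \ref{thm:A}, holds with no regularity assumption on the $E_i$. It does not.

\begin{proposition}[\textbf{A singular limit with bounded index}]\label{prop:cross}
Let $n\ge3$ and $E=\{\sin x_1\sin x_2>0\}\subset(\R/2\pi\mathbb Z)^n$. For $s$ close to $1$, the set $E$ is $s$-minimal and has Morse index at most $4$. Hence Theorem \ref{thm:B} fails if \eqref{eq:small} is weakened to $\cH^{n-2}(\sing\partial E_i)<\infty$.
\end{proposition}

The closest earlier work is the following. Minimisers were treated in \cite{ADM}. For stable sets, curvature and sheet separation estimates uniform in $s$ were introduced by Chan--Dipierro--Serra--Valdinoci \cite{CDSV}, and Theorem \ref{thm:F} builds on them. Dipierro--Serra--Tsiamis--Valdinoci \cite{DSTV} recently extended these estimates to $\R^n$, $n\le7$. They deduced the optimal regularity of the min-max $s$-minimal surfaces for each $s$ close to $1$, and also proved a compactness theorem for stable cones in $\R^8$. For merely stationary sets in $\R^n$ and \emph{fixed} $s$, compactness is due to Millot--Sire--Wang \cite{MSW}, finiteness of the perimeter to Wang--Wei--Wu \cite{WWW}, and $\ep$-regularity to Wang--Wang \cite{WW}. The expectation that the planar cross is stable under inner variations for $s$ near $1$, which suggested Proposition \ref{prop:cross}, is recorded by Caselli \cite{Cas}.

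\section{Overview of the article and further directions}

Put $\sg=1-s$. We work with the energy $\sg z^\sg|\nabla U|^2$ of the Caffarelli--Silvestre extension, which is easily seen to concentrate on a stationary rectifiable varifold. The difficulty is integrality. The energy is spread over the exponentially small heights $z=\kappa^{1/\sg}$, $0<\kappa<1$, so two sheets at distance $\kappa^{1/\sg}$ would carry density $2\kappa$. A similar mechanism does produce non-integer densities for Ginzburg--Landau vortices \cite{PS}.

Where the limit has density $\theta$, we study one well-chosen line normal to it, in the spirit of \cite{Lin}. A splitting argument like those of Allard \cite{All} and Hutchinson--Tonegawa \cite{HT} shows that at most $\theta$ sheets are seen along this line at each of the above scales. On the other hand, consecutive sheets have opposite orientations, so their interaction \emph{lowers} the energy, and at least $\theta$ sheets are needed. Thus $\theta$ is an integer and each sheet has density one. The Reifenberg theorems of Naber--Valtorta \cite{NV}, used for fixed $s$ in \cite{WWW,WW}, then control the area of these sheets at all smaller scales. The rest of the boundary has small Hausdorff content and is handled by iteration.

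For Theorem \ref{thm:B} we follow the plan of Tonegawa--Wickramasekera \cite{TW}: we exclude junctions by slicing with two-planes, and apply the regularity theorem of \cite{Wic}. Here stability controls only a fractional seminorm of the normal. We show that, at a suitable scale, this gives an $L^2$ curvature bound for a level curve of a mollification of $\chi_E$.

We do not recover the $C^{2,\alpha}$ graphical convergence and the sheet separation which \cite{F} also proves for $n=3$. For $n\le7$ these should follow from a Riemannian version of \cite{DSTV}. For $n\ge8$ the corresponding local statement is false, since there are singular stable cones which converge to a double hyperplane \cite{DPW,DSTV}. We also leave open whether \eqref{eq:small} can be relaxed to $\cH^{n-2}(\sing\partial E_i)=0$.

\section{Setting}\label{sec:setting}

\subsection{Definitions}

Throughout, $(M^n,g)$ is closed and, without loss of generality, connected, with distance $d$ and heat kernel $H_M$. We assume $\sg=1-s\le1/4$. As in \cite{CFS2,F}, set
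\[
K(p,q)=\frac{s/2}{\Gamma(1-s/2)}\int_0^\infty H_M(p,q,t)\frac{dt}{t^{1+s/2}},\qquad \Per_s(E)=2\int_E\int_{E^c}K .
\]
On $\R^n$ this kernel is $\alpha_{n,s}|x-y|^{-n-s}$, where $\pi\alpha_{n,1}\omega_{n-1}=1$ and $\omega_{n-1}$ is the volume of the unit ball of $\R^{n-1}$. On $M$ it is smooth off the diagonal and satisfies, uniformly in $s$,
\begin{equation}\label{eq:K}
c\le d^{n+s}K\le C,\qquad |K-\alpha_{n,s}d^{-n-s}|\le Cd^{1-n-s},\qquad|\partial_x^a\partial_h^b\,[K(x,x+h)]|\le C_{a,b}|h|^{-n-s-|b|},
\end{equation}
the last in small normal charts; see \cite{CFS2} and \cite[Sections 3.1 and 4.2]{F}.

If $\Per_s(E)<\infty$ and $\psi^t_X$ is the flow of a smooth vector field $X$, then $t\mapsto\Per_s(\psi_X^t(E))$ is smooth \cite{CFS2}. The set $E$ is \emph{$s$-minimal} if the first derivative at $t=0$ vanishes for all $X$. We denote the second derivative by $I(X)$. The \emph{Morse index} is at most $\p$ if $I$ is not negative definite on any space of dimension $\p+1$.

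We let $\partial E$ be the closed set of points all of whose neighbourhoods meet both $E$ and $E^c$ in positive measure. After changing $E$ on a null set, $u=\chi_E-\chi_{E^c}$ is locally constant off $\partial E$. The set $\reg\partial E$ consists of the points near which $\partial E$ is an embedded $C^2$ hypersurface, and $\sing\partial E=\partial E\setminus\reg\partial E$. The outer normal is $\nu$, and $\cH^{n-1}_\infty$ is the Hausdorff content. By Federer's criterion, wherever $\cH^{n-1}(\partial E)$ is finite, $E$ has finite perimeter and $|D\chi_E|\le\cH^{n-1}\llcorner\partial E$.

\emph{Until the end of Section \ref{sec:index}, all sets $E$ are $s$-minimal with $\sg\Per_s(E)\le\Lambda$. Unless stated otherwise, constants depend only on $M$ and $\Lambda$.}

\subsection{Fundamental properties of the extension}

On $\widetilde M=M\times[0,\infty)$, with the product metric and half-balls $\widetilde B_r(p)$ centred at $(p,0)$, define
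\begin{equation}\label{eq:ext}
U(\cdot,z)=\frac{z^s}{2^s\Gamma(s/2)}\int_0^\infty e^{-z^2/4t}\,e^{t\Delta}u\,\frac{dt}{t^{1+s/2}},\qquad dm=\frac\pi4\,\sg z^\sg\,dV\,dz,\qquad\mu=|\nabla U|^2m .
\end{equation}
By \cite{CS,ST,CFS2} (see \cite[Section 3.1.3]{F}), $|U|\le1$, $\dv(z^\sg\nabla U)=0$, the function $U$ minimises $\int|\nabla U|^2dm$ among functions with trace $u$, and
\begin{equation}\label{eq:total}
\sg\Per_s(E)=\frac{2\beta_s}\pi\,\mu(\widetilde M),\qquad\beta_s=\frac{2^{s-1}\Gamma(s/2)}{\Gamma(1-s/2)}\to1\quad\text{as }s\to1 .
\end{equation}
The Euclidean version of this minimality gives the following trace inequality in any chart. If $\eta$ is a compactly supported cutoff equal to $1$ on $\Omega\times\{0\}$, then
\begin{equation}\label{eq:trace}
\frac{\pi\alpha_{n,s}}{\beta_s}\,\sg\int_{E\cap\Omega}\int_{\Omega\setminus E}\frac{dx\,dy}{|x-y|^{n+s}}\le\frac\pi4\,\sg\int z^\sg|D(\eta U)|^2\,dx\,dz .
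\end{equation}

Let $Y$ be a smooth compactly supported field on $\widetilde M$ which is tangent to $\{z=0\}$. Let $\Psi^t$ be its flow, $X=Y(\cdot,0)$, and $\mathcal E_Y(t)=\int|\nabla(U\circ\Psi^{-t})|^2dm$. A change of variables shows that $\mathcal E_Y$ is smooth. By minimality, $\frac{2\beta_s}{\pi}\mathcal E_Y(t)\ge\sg\Per_s(\psi_X^t(E))$, with equality at $t=0$. Comparing first and second derivatives gives
\begin{gather}
\int\Big[\Big(\dv Y+\sg\frac{Y^z}z\Big)|\nabla U|^2-2\langle\nabla_{\nabla U}Y,\nabla U\rangle\Big]dm=0,\label{eq:stat}\\
\sg I(X)\le\frac{2\beta_s}\pi\,\mathcal E_Y''(0).\label{eq:second}
\end{gather}

\begin{lemma}\label{lem:grad}
We have $\mu(\{z\ge1\})\le C\sg$, and
\begin{equation}\label{eq:grad}
z|\nabla U(p,z)|\le C\big(1+\dist(p,\partial E)/z\big)^{-s}\qquad\text{for }z\le1 .
\end{equation}
\end{lemma}

\begin{proof}
The first bound is Caccioppoli's inequality with a cutoff in $z$ which equals $1$ on $[1,L]$ and is supported in $[1/2,2L]$, as $L\to\infty$. For the second, let $\delta=\dist(p,\partial E)$. If $\delta>0$, then $|u-u(p)|\le2\eta$ for a smooth $\eta\ge0$ with $\eta(p)=0$ and $|\Delta\eta|\le C\delta^{-2}$. Hence $|e^{t\Delta}u(p)-u(p)|\le C\min\{1,t/\delta^2\}$, and \eqref{eq:ext} gives $|U(p,z)-u(p)|\le C(z/\delta)^s$. Now use the interior gradient estimate on the ball of radius $z/2$ about $(p,z)$, applied to $U$ if $\delta\le4z$ and to $U-u(p)$ otherwise.
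\end{proof}

\subsection{Monotonicity formula}

For fixed $s$, monotonicity is known from \cite{CRS,MSW,CFS2} and a lower density bound from \cite{MSW}. We need versions which are uniform in $s$. Fix a smooth $\chi:[0,\infty)\to[0,\infty)$ with $\chi'<0$ on $[0,1)$, $\chi=0$ on $[1,\infty)$, and $\int_{\R^{n-1}}\chi(|x|^2)dx=1$. Put $\varrho_p^2=d(p,\cdot)^2+z^2$, $R_p=\frac12\nabla\varrho_p^2$, and
\[
\Theta(p,r)=r^{s-n}\int\chi(\varrho_p^2/r^2)\,d\mu+C_0r^2 .
\]
We write $\nabla_x$ for the gradient along $M$.

\begin{lemma}\label{lem:mon}
There are $C_0,c_0,r_0>0$ such that the following hold for $r\le r_0$ and $\sg$ small.
\begin{enumerate}
\item[(i)] $\Theta(p,r)\le C$, $\mu(\widetilde B_r(p))\le Cr^{n-s}$, and
\begin{equation}\label{eq:mon}
r\,\partial_r\Theta(p,r)\ge r^2+c\,r^{s-n-2}\int_{\widetilde B_{r/2}(p)}\langle R_p,\nabla U\rangle^2dm .
\end{equation}
\item[(ii)] If $\phi$ is smooth, supported in $\widetilde B_r(p)$, and $|\phi|+r|\nabla\phi|\le1$, then
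\[
\Big|\int\phi\,\big(|\nabla U|^2-2|\nabla_xU|^2\big)\,dm\Big|\le C\sqrt\sg\,r^{n-s}.
\]
\item[(iii)] If $p\in\partial E$, then $\Theta(p,r)\ge c_0$ and $\int_{\widetilde B_r(p)}|\nabla_xU|^2dm\ge c\,r^{n-s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $Y=\chi(\varrho_p^2/r^2)R_p$ in \eqref{eq:stat}. Since $\nabla R_p=\mathrm{Id}+O(r^2)$ and $R_p^z=z$, the function $\Theta_0=\Theta-C_0r^2$ satisfies
\[
r\,\partial_r\Theta_0=4r^{s-n-2}\int|\chi'(\varrho_p^2/r^2)|\,\langle R_p,\nabla U\rangle^2dm+O(r^2)\,\Theta_0 .
\]
Thus $e^{Cr^2}\Theta_0$ is nondecreasing, and $\Theta_0\le C$ by \eqref{eq:total}. Taking $C_0$ large and reducing $r_0$ gives (i).

(ii) Take $Y=z\phi\,\partial_z$ in \eqref{eq:stat}. The left side of (ii) is then at most $\sg\mu(\widetilde B_r)+3r^{-1}\int_{\widetilde B_r}z\,d\mu$. By \eqref{eq:grad},
\[
\int_{\widetilde B_r}z\,d\mu\le C\int_{\widetilde B_r}|\nabla U|\,dm\le C\big(\mu(\widetilde B_r)\,m(\widetilde B_r)\big)^{1/2}\le C\sqrt\sg\,r^{n-s+1}.
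\]

(iii) In normal coordinates at $p$, slide a small cube from a density point of $E$ to one of $E^c$. This gives cubes $\Omega$ with $|E\cap\Omega|=|\Omega|/2$, with side $\ell$ arbitrarily small and centre $q$ arbitrarily close to $p$. The Poincar\'e inequality of \cite[Theorem 1]{BBM} states that, for $s\geq 1/2$,
\[
\int_\Omega|u-u_\Omega|\le C_n\,\sg\,\ell^s\iint_{\Omega\times\Omega}\frac{|u(x)-u(y)|}{|x-y|^{n+s}},
\]
where $u_\Omega$ is the mean. Together with \eqref{eq:trace} it yields $c\,\ell^{n-s}\le\mu(\widetilde B_{C\ell}(q))+C\sg\ell^{n-s}$. So $\Theta(q,2C\ell)\ge c_0$, and $\Theta(q,r)\ge c_0$ by monotonicity. Let $q\to p$. Finally, reduce $r_0$ so that $C_0r_0^2\le c_0/2$, and use (ii) for the last bound.
\end{proof}

\subsection{Blow-up sequences}

Let $E_i$ be $s_i$-minimal with $s_i\to1$. We obtain a \emph{blow-up sequence} by viewing $E_i$ in charts
\[
\varphi_i(x)=\exp_{p_i}(v_i+\lambda_ix),\qquad v_i\to0,\quad\lambda_i\to0,
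\]
where $T_{p_i}M$ is identified isometrically with $\R^n$. We use the metric $g_i=\lambda_i^{-2}\varphi_i^*g$, which converges smoothly on compact sets to the Euclidean one and satisfies $|Dg_i|\le C\lambda_i$. We keep the names $E_i$ and $U_i$ for $\varphi_i^{-1}(E_i)$ and $U_i(\varphi_i(x),\lambda_iz)$, and define $m_i,\mu_i$ using $g_i$. This multiplies $\mu_i$ by $\lambda_i^{s_i-n}$. We put $\Theta_i(x,r)=\Theta(\varphi_i(x),\lambda_ir)$. The identity \eqref{eq:stat}, the bound \eqref{eq:grad} and Lemma \ref{lem:mon} are invariant under this rescaling, except that the term $r^2$ in \eqref{eq:mon} becomes $\lambda_i^2r^2$. In blow-up charts, balls, distances and Hausdorff measures are Euclidean unless we say otherwise.

If $y_i\in\R^n$ and $r_i>0$ are bounded, composing $\varphi_i$ with $x\mapsto y_i+r_ix$ gives another blow-up sequence, the \emph{blow-up at $(y_i,r_i)$}.

\section{Compactness under an area bound}

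\subsection{Convergence of the energy to a rectifiable varifold}

\begin{proposition}\label{prop:limit}
Consider a sequence in $N=M$ with $s_i\to1$, or a blow-up sequence in $N=\R^n$. Along a subsequence, there are a stationary rectifiable $(n-1)$-varifold $V$ in $N=N\times\{0\}$ and a set $E_\infty\subset N$ with the following properties.
\begin{enumerate}
\item[(a)] $\mu_i\to\|V\|$ as Radon measures on $N\times[0,\infty)$. For continuous $\Phi$ with compact support,
\[
2\int\Phi\big(x,z,(\nabla_xU_i)^\perp\big)|\nabla_xU_i|^2\,dm_i\to\int\Phi(x,0,T)\,dV(x,T).
\]
\item[(b)] $\partial E_i\to\spt V$ locally in the Hausdorff sense, and $cr^{n-1}\le\|V\|(B_r(x))\le Cr^{n-1}$ for $x\in\spt V$ and $r\le r_0/2$ (all $r$ if $N=\R^n$). On each compact subset of $N\setminus\spt V$, eventually $u_i=u_\infty:=\chi_{E_\infty}-\chi_{E_\infty^c}$.
\item[(c)] If $N=\R^n$, then $|D\chi_{E_\infty}|\le\|V\|$, and whenever $x_i\to x$,
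\[
\Theta_i(x_i,r)\to\Theta_V(x,r):=r^{1-n}\int\chi(|y-x|^2/r^2)\,d\|V\|(y).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Pass to a subsequence along which both sequences of measures in (a) converge. Since $m_i\to0$ locally, \eqref{eq:grad} shows that the limits live on $\{z=0\}$. The second limit defines $V$, and Lemma \ref{lem:mon}(ii) identifies the first with $\|V\|$. Now use \eqref{eq:stat} with $Y=\eta(z)X(x)$, where $X$ is a field on $N$ and $\eta$ is a cutoff equal to $1$ near $0$. In the limit we get $\int\dv_TX\,dV=0$.

If $B_{2r}(x)\cap\partial E_i=\emptyset$ for infinitely many $i$, then for these $i$ \eqref{eq:grad} gives $\mu_i(\widetilde B_r(x))\le C_r\sg_i\int_0^rz^{-\sg_i}dz\to0$, so $x\notin\spt V$. Conversely, Lemma \ref{lem:mon} gives the two mass bounds at every accumulation point of the $\partial E_i$. This proves the Hausdorff convergence. Allard's rectifiability theorem \cite[5.5]{All} applies, since $V$ is stationary with positive density. Passing to a further subsequence, the signs of $u_i$ stabilise on each component of $N\setminus\spt V$. As $\spt V$ is Lebesgue null, $E_i\to E_\infty$ in $L^1_{\rm loc}$.

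For a ball $\Omega\subset\R^n$, \cite[Theorem 2]{ADM} gives
\[
\liminf_i\sg_i\int_{E_i\cap\Omega}\int_{\Omega\setminus E_i}|x-y|^{-n-s_i}\ge\omega_{n-1}|D\chi_{E_\infty}|(\Omega).
\]
The right side of \eqref{eq:trace} tends to $\int\eta^2d\|V\|$. Hence $|D\chi_{E_\infty}|(\Omega)\le\|V\|(\overline\Omega)$ for all balls, which proves the inequality in (c). The rest of (c) follows from (a).
\end{proof}

From now on, ``the sequence converges to $V$'' refers to Proposition \ref{prop:limit}. We do not yet know that $[\partial E_i]\to V$. By a diagonal argument, every tangent cone of $V$ is the limit of a blow-up sequence of the $E_i$. The indices in this argument can be taken as large as we wish.

Write $x=(x',x_n)$ and $P=\{x_n=0\}$. A blow-up sequence is \emph{horizontal} if $|D_{x'}U_i|^2m_i\to0$ on compact sets.

\begin{lemma}\label{lem:hor}
Let a horizontal blow-up sequence converge to $V$. Then $V=\sum_k\theta_k[\{x_n=a_k\}]$ is a finite sum of planes with weights $\theta_k\ge c_0$. Call a plane a \emph{jump} if $u_\infty$ changes sign across it. Jumps have weight at least $1$. Moreover, $U_i$ converges in $C^1_{\rm loc}(\{z>0\})$ to a function $U_\infty(x_n,z)$, and
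\begin{equation}\label{eq:1d}
\frac\pi4\int_\R|\nabla U_\infty(x_n,1)|^2dx_n\le\text{number of jumps}.
\end{equation}
\end{lemma}

\begin{proof}
By (a), almost all tangent planes of $V$ equal $P$. By stationarity, $\|V\|$ is then the product of $dx'$ and a measure on $\R$. As $r\to0$, $\Theta_V(x,r)$ tends to the mass which this measure gives to $\{x_n\}$. As $r\to\infty$, it tends to the total mass. Since $c_0\le\Theta_V\le C$ on $\spt V$, the first claim follows. Jumps have weight at least $1$ by (c).

By interior estimates, subsequences of $U_i$ converge to bounded harmonic functions. By \eqref{eq:grad}, these attain the boundary values $u_\infty$ off the planes. So the limit is the Poisson extension of $u_\infty$. If the jumps are at $b_1<\dots<b_N$, then $|\nabla U_\infty|=\frac2\pi\big|\sum_j(-1)^j(x_n+\mathrm iz-b_j)^{-1}\big|$. By residues, the left side of \eqref{eq:1d} equals
\[
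N+2\sum_j\sum_{k>j}(-1)^{k-j}\frac4{4+(b_k-b_j)^2}.
\]
Each inner sum is alternating, has terms of decreasing size, and starts with a negative term. Hence it is nonpositive.
\end{proof}

\subsection{Integrality}

In this subsection we consider a blow-up sequence converging to $V$, and we assume that
\begin{equation}\label{eq:flat}
V=\theta[P]\ \text{ in }(-4,4)^n,\qquad\theta>0 .
\end{equation}
Then $c_0\le\theta\le C$. Let $Q=[-1,1)^{n-1}$. Fix a cutoff $\zeta(x_n,z)$ equal to $1$ on $[-1,1]\times[0,1]$ and supported in $(-2,2)\times[0,2)$. Let $f_i(x')$ and $h_i(x')$ be the densities of the projections to $\R^{n-1}$ of $\zeta\mu_i$ and $\zeta|D_{x'}U_i|^2m_i$. On $(-4,4)^{n-1}$, Proposition \ref{prop:limit}(a) gives $f_i\to\theta$ as measures and $h_i\to0$ in $L^1_{\rm loc}$.

Use \eqref{eq:stat} with $Y=\zeta\phi(x')e_j$, $j<n$, and the Cauchy--Schwarz inequality. This gives $Df_i=\dv T_i+b_i$ with $T_i,b_i\to0$ in $L^1_{\rm loc}$. Allard's strong constancy lemma \cite[1.(4)]{All2} states that nonnegative functions with this property which converge weakly to a constant converge in $L^1_{\rm loc}$. Thus
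\begin{equation}\label{eq:strong}
\int_{3Q}\big(|f_i-\theta|+h_i\big)\to0 .
\end{equation}
By the weak $L^1$ maximal inequality, there are $\delta_i\to0$ and $\mathcal G_i\subset Q$ with $|Q\setminus\mathcal G_i|\to0$ such that
\begin{equation}\label{eq:good}
\int_{B'_r(x')}\big(|f_i-\theta|+h_i\big)\le\delta_ir^{n-1}\qquad\text{for all }x'\in\mathcal G_i,\ r\le1 .
\end{equation}
Here $B'_r$ denotes a ball in $\R^{n-1}$. Choose any $x_i'\in\mathcal G_i$, and put
\[
\ell_i=\{x_i'\}\times(-1,1),\qquad S_i(r)=\{y\in\ell_i:\dist(y,\partial E_i)\le r\}.
\]

Call a sequence of scales $r_i\to0$ \emph{visible} if $\liminf_ir_i^{\sg_i}>0$. Let $r_i$ be visible, and let $y_i\in\ell_i$ satisfy $\dist(y_i,\partial E_i)=O(r_i)$, so that $\dist(y_i,P)\to0$. Then the blow-up at $(y_i,r_i)$ is horizontal. Indeed, by \eqref{eq:good}, the rescaled measure $|D_{x'}U_i|^2m_i$ gives $\widetilde B_R$ mass at most
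\[
r_i^{s_i-n}\,\delta_i(Rr_i)^{n-1}=\delta_iR^{n-1}r_i^{-\sg_i}\to0 .
\]
Any limit of this blow-up contains at least one plane. A \emph{family at scale $r_i$} consists of sequences $y_i^1,\dots,y_i^J$ of such points, defined along a subsequence, whose blow-ups converge and which satisfy $|y_i^j-y_i^k|/r_i\to\infty$ for $j\ne k$. The \emph{planes of the family} are those of its $J$ limits, counted separately.

\begin{lemma}[\textbf{Splitting}]\label{lem:split}
The weights of the planes of a family add up to at most $\theta$.
\end{lemma}

\begin{proof}
Let $W$ be the sum of the weights, and let $d_i=\max_{j,k}|y_i^j-y_i^k|$, which tends to $0$. We prove by induction on $J$ that
\begin{equation}\label{eq:split}
W\le\liminf_i\Theta_i(y_i^1,R_i)\qquad\text{whenever }R_i\le1\text{ and }r_i+d_i=o(R_i).
\end{equation}
The lemma is the case $R_i=1$. If $J=1$ and $V^1$ is the limit of the blow-up, monotonicity gives $\Theta_{V^1}(0,R)=\lim_i\Theta_i(y_i^1,Rr_i)\le\liminf_i\Theta_i(y_i^1,R_i)$. Let $R\to\infty$.

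If $J>1$, then $d_i/r_i\to\infty$, so $d_i$ is visible. Pass to a subsequence which realises the lower limit in \eqref{eq:split}, along which the blow-up at $(y_i^1,d_i)$ converges to some $V'$, and along which the points $(y_i^j-y_i^1)/d_i$ converge. Group the indices $j$ according to these limit points. There are at least two groups, and their limit points lie on distinct planes of $V'$. Apply the inductive hypothesis to each group with $R_i=\ep d_i$, and let $\ep\to0$. The total weight of the group is then at most the weight of the corresponding plane of $V'$. So $W$ is at most the total weight of $V'$, and we conclude by the case $J=1$ at scale $d_i$.
\end{proof}

In particular $J\le\theta/c_0$. Hence, given any subsequence, we can choose along a further subsequence a \emph{maximal} family at scale $r_i$, meaning one with $J\ge0$ as large as possible. It has the following property, since otherwise we could add a point to it:
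\begin{equation}\label{eq:max}
\text{for each $L$ there is $L'$ such that }\ S_i(Lr_i)\subset\bigcup_jB_{L'r_i}(y_i^j)\ \text{ for all large }i .
\end{equation}

\begin{proposition}\label{prop:line}
Under \eqref{eq:flat}, $\theta$ is an integer. There is $\kappa\in(0,1)$ such that the following holds with $\rho_i=\kappa^{1/\sg_i}$. For any choice of $x_i'\in\mathcal G_i$, every subsequence has a further subsequence with a maximal family at scale $\rho_i$ which has exactly $\theta$ planes, all of them jumps of weight $1$.

Moreover, for large $i$ all the segments $\{x'\}\times(-1,1)$ with $x'\in\mathcal G_i$ meet $\partial E_i$, and $u_\infty$ changes sign across $P$ if and only if $\theta$ is odd.
\end{proposition}

\begin{proof}
Let $\kappa\in(0,1/4)$. The constants $C$ below depend neither on $\kappa$ nor on the choice of $x_i'$.

\step1 We show that, for large $i$,
\begin{equation}\label{eq:cover}
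S_i(r)\text{ is covered by $C$ intervals of length $r$, for every }r\ge\rho_i .
\end{equation}
It suffices to exclude that, along a subsequence and for some $r_i\in[\rho_i,1]$, the set $S_i(r_i)$ contains $k>3\theta/c_0\ge3$ points at mutual distances at least $r_i$. Since $S_i(r_i)\subset\{|x_n|\le r_i+o(1)\}$, this would force $r_i\to0$, so that $r_i$ is visible. Along a further subsequence, group together the points at distance $O(r_i)$ from each other, and take one point from each group to form a family. In the limit, each of the $k$ points lies within distance $1$ of a plane, and each plane accounts for at most three points. By Lemma \ref{lem:split} there are at most $\theta/c_0$ planes, a contradiction.

\step2 We select a height at which almost all the energy is seen. Let $D_i=B'_{\rho_i}(x_i')$, let $d_i(x_n)=\dist((x_i',x_n),\partial E_i)$, and let
\[
e_i(x',z)=\frac\pi4\,z\int_{-1}^1|\nabla U_i|^2(x',x_n,z)\sqrt{\det g_i}\,dx_n .
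\]
For $x'\in D_i$ and $z\in[\rho_i,1]$, \eqref{eq:grad} gives $|\nabla U_i|^2\le Cz^{-2}(1+d_i/z)^{-3/2}$. Summing over dyadic values of $d_i/z$ with the help of \eqref{eq:cover}, we get
\begin{equation}\label{eq:tail}
e_i(x',z)\le C,\qquad z\int_{\{d_i>Lz\}}|\nabla U_i|^2(x',x_n,z)\,dx_n\le CL^{-1/2}\quad(L\ge1).
\end{equation}

By \eqref{eq:good}, $\int_{D_i}f_i=(\theta+o(1))|D_i|$. The region where $|x_n|\ge1$ or $z\ge1$ contributes $O(\sg_i)|D_i|$ to this integral, by \eqref{eq:grad}. We claim that the region $\{|x_n|<1,\ z<\rho_i\}$ contributes at most $C\kappa|D_i|$. Indeed, by \eqref{eq:cover}, its part where $d_i\le2\rho_i$ is covered by $C$ half-balls of radius $C\rho_i$. These have measure at most $C\rho_i^{n-s_i}=C\kappa\rho_i^{n-1}$. By \eqref{eq:grad} and \eqref{eq:cover}, the remaining part has measure at most
\[
C\sg_i|D_i|\int_0^{\rho_i}z^{-\sg_i}dz\int_{\{d_i>2\rho_i\}}d_i^{-2s_i}dx_n\le C\sg_i|D_i|\,\rho_i^{s_i}\rho_i^{1-2s_i}\le C\kappa|D_i| .
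\]
In the region $\rho_i\le z\le1$ we substitute $t=z^{\sg_i}$, and conclude that
\[
\frac1{|D_i|}\int_{D_i}\int_\kappa^1e_i(x',t^{1/\sg_i})\,dt\,dx'\ge\theta-C\kappa-o(1).
\]
Since $e_i\le C$, there are $x_i''\in D_i$ and $z_i$ with
\[
2\kappa\le z_i^{\sg_i}\le1-\kappa,\qquad e_i(x_i'',z_i)\ge\theta-C\kappa-o(1).
\]
The scale $z_i$ is visible, and $\rho_i/z_i\le2^{-1/\sg_i}\to0$.

\step3 We count the jumps. Take a maximal family at scale $z_i$, and let $N$ be its number of jumps. To bound $e_i(x_i'',z_i)$, use \eqref{eq:tail} on $\{d_i>Lz_i\}$, and use \eqref{eq:max} and Lemma \ref{lem:hor} on $\{d_i\le Lz_i\}$. This gives $\limsup_ie_i(x_i'',z_i)\le N+CL^{-1/2}$ for every $L$. Since jumps have weight at least $1$, Lemma \ref{lem:split} gives $N\le\theta$. Therefore
\[
\theta-C\kappa\le N\le\theta .
\]
As $\kappa$ is arbitrary, $\theta$ is an integer. We now fix $\kappa$ with $C\kappa<1$, so that $N=\theta$.

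\step4 We descend to the scale $\rho_i$. For a maximal family at any visible scale $r_i$ and for $L'$ large, \eqref{eq:max} shows that $u_i$ is locally constant on $\ell_i$ outside the disjoint intervals $\ell_i\cap B_{L'r_i}(y_i^j)$. It changes sign across the $j$-th interval exactly when the $j$-th limit has an odd number of jumps.

By Step 3, there are thus $\theta+1$ successive points of $\ell_i$ at which $u_i$ alternates in sign, and whose distances to $\partial E_i$ are at least a fixed multiple of $z_i$. Take a maximal family at scale $\rho_i=o(z_i)$. Between any two consecutive points there must be one of its intervals which carries a jump. So this family has at least $\theta$ jumps. By Lemma \ref{lem:split} it has no other planes, and all its weights are $1$. The sign changes along $\ell_i$ also give the last two assertions, since the points $x_i'$ and the initial subsequence were arbitrary.
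\end{proof}

\begin{corollary}\label{cor:int}
Every varifold $V$ in Proposition \ref{prop:limit} is integral. Up to an $\cH^{n-1}$-null set, its multiplicity is odd exactly on $\partial^*E_\infty$. Moreover, for any sequence with $s_i\to1$ and any $p_i\in\partial E_i$,
\begin{equation}\label{eq:one}
\liminf_i\Theta_{E_i}(p_i,0^+)\ge1 .
\end{equation}
\end{corollary}

\begin{proof}
At $\|V\|$-almost every point the tangent cone is a plane with multiplicity $\theta$. It is the limit of a blow-up sequence, to which Proposition \ref{prop:line} applies. We can arrange that the limit set of this sequence is a blow-up of $E_\infty$. The set $E_\infty$ has locally finite perimeter since $\partial E_\infty\subset\spt V$. Its blow-ups are half-spaces on $\partial^*E_\infty$ and are trivial at $\cH^{n-1}$-almost every other point. This gives the parity.

For \eqref{eq:one}, choose $\lambda_i\to0$ with $\Theta_{E_i}(p_i,\lambda_i)\le\Theta_{E_i}(p_i,0^+)+1/i$, and blow up at $p_i$ at scale $\lambda_i$. Any limit $V$ is stationary and integral with $0\in\spt V$. So $\Theta_V(0,1)\ge1$ by the classical monotonicity formula.
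\end{proof}

\subsection{The area of a sheet of multiplicity one}

For a measure $\fm$ on $\R^n$, let $\mathsf D_\fm(x,r)=\inf_Lr^{-n-1}\int_{B_r(x)}\dist(y,L)^2d\fm(y)$, the infimum being over affine hyperplanes. Consider the condition
\begin{equation}\label{eq:carl}
\int_{B_r(x)}\int_0^r\mathsf D_\fm(y,t)\,\frac{dt}t\,d\fm(y)\le\delta\,r^{n-1}\qquad\text{for all }B_r(x)\subset B_2 .
\end{equation}

\begin{theorem}[{\cite[Theorems 3.3 and 3.4]{NV}}]\label{thm:NV}
Given $\ep>0$, there is $\delta=\delta(n,\ep)>0$ such that:
\begin{enumerate}
\item[(i)] If the balls $B_{r_j}(x_j)\subset B_2$ are disjoint and $\fm=\sum_jr_j^{n-1}\delta_{x_j}$ satisfies \eqref{eq:carl}, then $\fm(B_1)\le C_n$.
\item[(ii)] If $S\subset B_2$ is Borel and $\fm=\cH^{n-1}\llcorner S$ satisfies \eqref{eq:carl}, then $\fm(B_r(x))\le(1+\ep)\omega_{n-1}r^{n-1}$ for all $B_r(x)\subset B_1$ with $x\in S$.
\end{enumerate}
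\end{theorem}

\begin{lemma}\label{lem:unit}
Let a blow-up sequence converge to $V$. Suppose that, in an open set $O$, we have $V=[P]$ and $u_\infty$ changes sign across $P$. Then $\cH^{n-1}\llcorner\partial E_i\to\cH^{n-1}\llcorner P$ and $[\partial^*E_i]\to[P]$ locally in $O$.
\end{lemma}

\begin{proof}
The claim is local. After a translation and a fixed dilation, it suffices to prove it in $B_1$ when $B_{100}\subset O$. Let $\Gamma_i=\partial E_i\cap B_4$ and $w_i(y,r)=8r\,(\partial_r\Theta_i)(y,8r)$. By Proposition \ref{prop:limit}(c) and \eqref{eq:one},
\[
\ep_i:=\sup_{y\in\Gamma_i}\int_0^4w_i(y,r)\frac{dr}r=\sup_{y\in\Gamma_i}\big(\Theta_i(y,32)-\Theta_i(y,0^+)\big)\to0 .
\]

\step1 For every finite measure $\fm$ on $\Gamma_i$, every $x\in\Gamma_i$ and $r\le4$, we claim that
\begin{equation}\label{eq:beta}
\mathsf D_\fm(x,r)\le Cr^{1-n}\int_{B_r(x)}w_i(y,r)\,d\fm(y).
\end{equation}
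We use the argument of \cite[Lemma 3.2]{WW}, which Lemma \ref{lem:mon} makes uniform in $s$. For $(\xi,z)\in\widetilde B_r(x)$ and $y\in B_r(x)$, put $A(y;\xi,z)=(\xi-y,z)\cdot DU_i(\xi,z)$. Since $R_y=(\xi-y,z)+O(\lambda_ir^2)$, \eqref{eq:mon} gives
\[
\int_{\widetilde B_r(x)}A(y;\cdot)^2dm_i\le2\int_{\widetilde B_r(x)}\langle R_y,\nabla U_i\rangle^2dm_i+C\lambda_i^2r^{n-s_i+4}\le Cr^{n-s_i+2}w_i(y,r).
\]
As a function of $y$, $A$ is affine with gradient $-D_\xi U_i(\xi,z)$. Its zero set is a competitor for $L$, so
\[
r^{n+1}\mathsf D_\fm(x,r)\,|D_\xi U_i(\xi,z)|^2\le\int_{B_r(x)}A(y;\xi,z)^2d\fm(y).
\]
Integrating over $\widetilde B_r(x)$ with respect to $m_i$ and using Lemma \ref{lem:mon}(iii) gives \eqref{eq:beta}.

Now let $\rho\ge0$ and $r\le4$. Suppose that $\fm(B_t(y))\le at^{n-1}$ for all $y$ and $\rho\le t\le2r$, and that $\mathsf D_\fm(y,t)=0$ for $y\in\spt\fm$ and $t<\rho$. Then \eqref{eq:beta} and Fubini's theorem give, for any $x$,
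\begin{equation}\label{eq:fub}
\int_{B_r(x)}\int_0^r\mathsf D_\fm(y,t)\frac{dt}t\,d\fm(y)\le Ca\,\ep_i\,\fm(B_{2r}(x))\le Ca^2\ep_ir^{n-1}
\end{equation}
if $r\geq\rho$, while the left side vanishes if $r<\rho$.

\step2 We bound the area. Let $B_\rho(x_j)$ be disjoint balls centred on $\Gamma_i$, and let $\fm=\rho^{n-1}\sum_j\delta_{x_j}$. For $i$ large, independently of $\rho$, we claim that $\fm(B_r(x))\le C_nr^{n-1}$ for all $x$ and all $r=2^k\rho\le2$. This is clear for $k=0$, after enlarging $C_n$. If it holds up to radius $r/2$, then by covering it holds for all radii in $[\rho,4r]$ with a larger dimensional constant $a$. By \eqref{eq:fub}, Theorem \ref{thm:NV}(i) applies to $\fm\llcorner B_r(x)$ in $B_{2r}(x)$, and this proves the claim at radius $r$.

Taking maximal collections of balls and letting $\rho\to0$, we obtain $\cH^{n-1}(\Gamma_i\cap B_r(x))\le C(n)r^{n-1}$ for all $x$ and $r$. So \eqref{eq:fub} applies to $\cH^{n-1}\llcorner(\partial E_i\cap B_2)$. By Theorem \ref{thm:NV}(ii),
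\[
\cH^{n-1}(\partial E_i\cap B_r(x))\le(1+o(1))\,\omega_{n-1}r^{n-1}\qquad\text{for }x\in\partial E_i,\ B_r(x)\subset B_1 .
\]

\step3 In $B_1$, any limit of $\cH^{n-1}\llcorner\partial E_i$ is supported on $P$, and by Step 2 it is at most $\cH^{n-1}\llcorner P$. On the other hand, $|D\chi_{E_i}|\le\cH^{n-1}\llcorner\partial E_i$ and $-D\chi_{E_i}\to\pm e_n\cH^{n-1}\llcorner P$. Hence both positive measures converge to $\cH^{n-1}\llcorner P$, and $(1\mp\nu\cdot e_n)|D\chi_{E_i}|\to0$. This is the varifold convergence.
\end{proof}

\begin{lemma}\label{lem:dec}
Under \eqref{eq:flat}, there is a partition $\partial E_i\cap(Q\times(-1,1))=G_i\cup Z_i$ such that
\[
\cH^{n-1}(G_i)\to\theta|Q|,\qquad[G_i\cap\partial^*E_i]\to\theta[Q\times\{0\}],\qquad\cH^{n-1}_\infty(Z_i)\to0 .
\]
\end{lemma}

\begin{proof}
Partition $Q$ into congruent cubes with side in $[\rho_i/2,\rho_i]$. Call a cube good if it meets $\mathcal G_i$, and bad otherwise. The bad cubes have total measure $o(1)$. Let $G_i$ and $Z_i$ be the parts of $\partial E_i$ over the good and the bad cubes.

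Choose good cubes $q_i$ and points $x_i'\in q_i\cap\mathcal G_i$, and take the family given by Proposition \ref{prop:line}. By \eqref{eq:max}, the part of $\partial E_i$ over $q_i$ lies within distance $O(\rho_i)$ of the points of the family. Apply Lemma \ref{lem:unit} near each of its $\theta$ planes. It follows that, over $q_i$, both $\partial E_i$ and $\partial^*E_i$ have area $(\theta+o(1))|q_i|$, and $\int(1-(\nu\cdot e_n)^2)=o(|q_i|)$. As the cubes and the subsequence were arbitrary, this holds uniformly over all good cubes. The first two claims follow.

Next, take a maximal $\rho_i$-separated subset of $Z_i$, with $N_i$ points. The half-balls of radius $\rho_i/2$ about these points are disjoint. They project into the union $\mathcal B_i$ of the tripled bad cubes, and $|\mathcal B_i|\to0$. By Lemma \ref{lem:mon}(iii) and \eqref{eq:strong},
\[
c\,\kappa N_i\rho_i^{n-1}=cN_i\rho_i^{n-s_i}\le\int_{\mathcal B_i}f_i\to0 .\qedhere
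\]
\end{proof}

\subsection{Convergence of the boundaries -- Proofs of Theorems \ref{thm:A} and \ref{thm:area}}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:area}]
\step1 Let a blow-up sequence converge to $V$, and let $\ep>0$. We show that, for large $i$, $\partial E_i\cap B_2$ is the union of a set of area at most $C_1$ and a set of content at most $C_1\ep$, where $C_1=C_1(M,\Lambda)$.

Let $\bar\theta=\bar\theta(M,\Lambda)$ bound the multiplicity. Call $B_r(x)$ \emph{fine} if, for all large $i$, $\partial E_i\cap B_r(x)$ is the union of a set of area at most $2^n\bar\theta r^{n-1}$ and a set of content at most $\ep r^{n-1}$. If $V$ has a tangent plane at $x$, then all small balls centred at $x$ are fine. Otherwise a diagonal sequence would contradict Lemma \ref{lem:dec}.

By Vitali's theorem, finitely many disjoint fine open balls, centred on $\spt V$ and contained in $B_3$, cover $\spt V\cap\overline B_2$ up to a compact set of area less than $\ep$. Their radii satisfy $\sum r^{n-1}\le C$ by Proposition \ref{prop:limit}(b). Cover the remainder by finitely many open balls with $\sum r^{n-1}\le C\ep$. By Hausdorff convergence, all these balls together cover $\partial E_i\cap B_2$ for large $i$. This proves the claim.

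\step2 We prove the upper area bound. Arguing by contradiction, Step 1 gives $s_0$ and $r_1$ such that, for all $s\ge s_0$, $r\le r_1$ and $p\in M$,
\[
\partial E\cap B_r(p)\subset G\cup\bigcup_jB_{t_j}(p_j),\qquad\cH^{n-1}(G)\le2C_1r^{n-1},\qquad\sum_jt_j^{n-1}\le\tfrac12r^{n-1}.
\]
Apply this again in each $B_{t_j}(p_j)$, and iterate. The sets $G$ of all generations have total area at most $4C_1r^{n-1}$. What is left has zero content, hence zero area. So $\cH^{n-1}(\partial E\cap B_r(p))\le4C_1r^{n-1}$, and $E$ has finite perimeter.

\step3 We show that $[\partial^*E_i]\to V$ in both cases of Proposition \ref{prop:limit}. Let $W$ be a subsequential limit, which exists by Step 2. It is supported on $\spt V$, and $\|W\|(B_r)\le Cr^{n-1}$. Hence $\|W\|\le C\|V\|$, and $W=\|V\|\otimes W_x$ for finite measures $W_x$ on the Grassmannians.

Almost every $x$ is a Lebesgue point of $x\mapsto W_x$ at which $V$ has a tangent plane $\theta[P]$. At such a point, the rescalings of $W$ converge to $(\theta\cH^{n-1}\llcorner P)\otimes W_x$. A diagonal argument gives a blow-up sequence which satisfies \eqref{eq:flat} and for which $[\partial^*E_i]$ converges to this varifold. In Lemma \ref{lem:dec} we now have $\cH^{n-1}(Z_i)\le C\cH^{n-1}_\infty(Z_i)\to0$, by Step 2. Therefore $W_x$ is the unit mass at $P$, and $W=V$.

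\step4 Step 3 and Proposition \ref{prop:limit}(b) apply to blow-ups centred on $\partial E_i$. Arguing by contradiction and adjusting $s_0$ and $r_1$, we get $|D\chi_E|(B_r(p))\ge cr^{n-1}$ for $p\in\partial E$, $r\le r_1$ and $s\ge s_0$. The measure $|D\chi_E|$ has zero density at $\cH^{n-1}$-almost every point outside $\partial^*E$. So $\cH^{n-1}(\partial E\setminus\partial^*E)=0$, and Theorem \ref{thm:area} is proved.

Finally, Proposition \ref{prop:limit}(a) and Lemma \ref{lem:grad} give $\mu_i(\widetilde M)\to\|V\|(M)$. Together with \eqref{eq:total}, Proposition \ref{prop:limit}(b), Corollary \ref{cor:int} and Step 3, this proves Theorem \ref{thm:A}.
\end{proof}

\section{Regularity of limits with bounded index}\label{sec:index}

In this section $n\ge3$, $s\ge s_0$, and constants may also depend on $\p$.

\subsection{Second variation formula}

The second variation of the fractional perimeter was computed in \cite{DPW,FFMMM} on $\R^n$, and in \cite[Proposition 5.1]{F} for $C^2$ boundaries in $M$. We need a version which allows singularities, and we obtain it by regularising the kernel as in those proofs. Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $[0,1/2]$ and $\vartheta=1$ on $[1,\infty)$. Put
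\[
K_\ep=\vartheta(d^2/\ep^2)K,\qquad H_\ep(p)=-\int_Mu(q)K_\ep(p,q)\,dV_q .
\]

\begin{lemma}\label{lem:second}
Let $O\subset M$ be a small normal coordinate ball. The form $I$ extends continuously to vector fields $X\in C^1_c(O)$. If $\spt X\cap\sing\partial E=\emptyset$ and $\xi=\langle X,\nu\rangle$, then
\begin{equation}\label{eq:I}
I(X)=\lim_{\ep\to0}\Big[2\int_{\partial E}\xi^2\,\partial_\nu H_\ep-4\iint_{\partial E\times\partial E}\xi(p)\xi(q)K_\ep(p,q)\Big].
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi_t(x)=x+tX(x)$ in coordinates, with Riemannian Jacobian $J_t$. With $K_0=K$, put
\[
F_\ep(t)=2\int_E\int_{E^c}K_\ep(\psi_t(p),\psi_t(q))J_t(p)J_t(q),\qquad\ep\ge0 .
\]
The last bound in \eqref{eq:K} also holds for $K_\ep$, uniformly in $\ep$, because $d^2$ is smooth and vanishes to second order on the diagonal. Hence the $k$-th $t$-derivative of the integrand is at most $C\|X\|_{C^1}^kK$ for small $t$ and $k\le2$. By dominated convergence, $F_\ep^{(k)}(0)\to F_0^{(k)}(0)$, and $F_0^{(k)}(0)$ is continuous in $X\in C^1$. In particular $F_0'(0)=0$ for all $X$. For smooth $X$, the difference $I(X)-F_0''(0)$ is the first variation along $DX\,X$, which vanishes. So $F_0''(0)$ is the desired extension.

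With $w_t=\chi_{\psi_t(E)}-\chi_E$ we have $F_\ep(t)-F_\ep(0)=2\int w_tH_\ep-2\iint w_t(p)w_t(q)K_\ep$. Since $K_\ep$ is smooth and $E$ has finite perimeter, the divergence theorem gives
\begin{equation}\label{eq:Fep}
F_\ep'(0)=2\int_{\partial E}H_\ep\,\xi,\qquad F_\ep''(0)=2\int_{\partial E}\big(\xi\,\partial_XH_\ep+aH_\ep\big)-4\iint_{\partial E\times\partial E}\xi(p)\xi(q)K_\ep,
\end{equation}
where $a=\xi\dv X-\langle DX\,X,\nu\rangle$.

The functions $H_\ep$ are locally bounded on $\reg\partial E$, uniformly in $\ep$. Indeed, in normal coordinates $y$ at a regular point $p$, \eqref{eq:K} shows that $K_\ep(p,\cdot)\,dV$ is radial up to $O(|y|^{1-n-s})$, and near $p$ the set $E$ differs from a half-space only within $\{|y_n|\le C|y'|^2\}$. Since $F_\ep'(0)\to0$ for all $X$, it follows that $\int_{\partial E}H_\ep\phi\to0$ for all $\phi\in C_c(O\cap\reg\partial E)$. Finally,
\[
\int_{\partial E}\xi\,\partial_XH_\ep=\int_{\partial E}\big(\xi^2\partial_\nu H_\ep-H_\ep\dv_{\partial E}(\xi X^{\rm tan})\big),
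\]
so \eqref{eq:I} follows from \eqref{eq:Fep}.
\end{proof}

We also need an upper bound for $I$. If $Y$ is a smooth compactly supported field on $\widetilde M$ with $Y^z=0$, then
\begin{equation}\label{eq:upper}
\sg I(Y(\cdot,0))\le C\int\big(|\nabla Y|^2+|Y|^2\big)\,d\mu .
\end{equation}
To see this, note that the flow preserves $z$. So $\mathcal E_Y(t)$ is the weighted energy of $U$ in the pulled-back metric $\tilde g_t=(\Psi^t)^*\tilde g$. At $t=0$ we have $\partial_t\tilde g_t=O(|\nabla Y|)$ and $\partial_t^2\tilde g_t=\mathcal L_{\nabla_YY}\tilde g+O(|\nabla Y|^2+|Y|^2)$. The Lie derivative contributes nothing to $\mathcal E_Y''(0)$, by \eqref{eq:stat}. Thus \eqref{eq:upper} follows from \eqref{eq:second}. The constant depends only on $n$ and a curvature bound, so it is uniform along blow-up sequences.

\subsection{An integral estimate for the normal}

\begin{proposition}\label{prop:curv}
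Consider a blow-up sequence of sets which have index at most $\p$ and satisfy \eqref{eq:small}. Let $B_4(x_0),\dots,B_4(x_\p)$ be disjoint balls. Then, for some $k$ and along a subsequence, the Euclidean normals satisfy
\begin{equation}\label{eq:curv}
\sg_i\iint_{(\partial E_i\cap B_2(x_k))^2}\frac{|\nu(x)-\nu(y)|^2}{|x-y|^{n+s_i}}\le C .
\end{equation}
\end{proposition}

\begin{proof}
Fix a large $i$, drop it from the notation, and work with the metric $g_i$. Note that the first bound in \eqref{eq:K} is scale invariant. Let $\delta\in(0,1)$. By \eqref{eq:small}, we can cover $\sing\partial E$ by finitely many balls centred on it, with radii $r_j<\delta$ and $\sum_jr_j^{n-2-s}\le1$. Smoothing the minimum of standard cutoffs, we get a function $\eta$ on $\widetilde M$ with values in $[0,1]$ which vanishes near $\sing\partial E\times\{0\}$, equals $1$ at distance more than $3\delta$ from it, and satisfies
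\[
\int|\nabla\eta|^2d\mu\le C\sum_jr_j^{-2}r_j^{n-s}\le C .
\]
Let $\zeta_k$ be the product of $\eta$ and a fixed cutoff which is supported in $B_3(x_k)\times[0,1)$ and equals $1$ on $B_2(x_k)\times\{0\}$.

Choose fields $X_k\in C^1_c(B_3(x_k)\setminus\sing\partial E)$ with $X_k=\zeta_k\nu$ on $\partial E$. By \eqref{eq:I} and Theorem \ref{thm:area}, the off-diagonal entries of $I$ on $X_0,\dots,X_\p$ are bounded by $C$. The index bound extends to $C^1$ fields by Lemma \ref{lem:second}, so $I(\sum a_kX_k)\ge0$ for some unit vector $(a_k)$. Hence $I(X_k)\ge-C$ for some $k$.

Let $\mathbf e_1,\dots,\mathbf e_n$ be the $g_i$-orthonormalisation of the coordinate frame, and put $\mathbf N=(\langle\mathbf e_l,\nu\rangle)_l\in\mathbb S^{n-1}$. Since $|\mathbf N|=1$, the terms with $\partial_\nu H_\ep$ in \eqref{eq:I} cancel in the following combination, and monotone convergence gives
\[
2\iint_{\partial E\times\partial E}\zeta_k(p)\zeta_k(q)\,|\mathbf N(p)-\mathbf N(q)|^2K(p,q)=\sum_{l=1}^nI(\zeta_k\mathbf e_l)-I(X_k)\le\frac C\sg .
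\]
The last inequality uses \eqref{eq:upper}. Let $\delta\to0$ along a sequence for which $k$ is constant. Fatou's lemma gives \eqref{eq:curv} with $\mathbf N$ in place of $\nu$.

The Euclidean normal is a uniformly smooth function of $x$ and $\mathbf N(x)$. Passing to it therefore costs at most $C\sg\iint|x-y|^{2-n-s}$. By Theorem \ref{thm:area}, this is at most $C\sg\sum_{j\ge0}2^{-j\sg}\le C$. Finally, pass to a subsequence along which $k$ does not depend on $i$.
\end{proof}

\subsection{Absence of junctions}

\begin{proposition}\label{prop:junction}
Let $V$ be the limit of a blow-up sequence of sets which have index at most $\p$ and satisfy \eqref{eq:small}. Then $\spt V$ is not a finite union of three or more distinct half-hyperplanes with a common boundary.
\end{proposition}

\begin{proof}
Suppose it is. Write $x=(y,a)\in\R^2\times\R^{n-2}$, so that the half-hyperplanes are $\R_+\tau_j\times\R^{n-2}$ for unit vectors $\tau_j\in\R^2$. Let $\nu_j\in\R^2$ be their unit normals. We may assume that $\tau_1$ and $\tau_2$ are linearly independent. By the constancy theorem, the multiplicity is constant on each half-hyperplane. Apply Proposition \ref{prop:curv} to balls centred on $\{y=0\}$. After a translation, \eqref{eq:curv} holds in $B_2$. Fix a small $L>0$; the constants below do not depend on it.

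\step1 We choose a scale. For $r>0$ we have $\int_r^\infty t^{-n-1}\,d(t^\sg)=\frac\sg{n+s}r^{-n-s}$. By \eqref{eq:curv} and Fubini's theorem, there are thus $\ep_i$ with $(10\ep_i)^{\sg_i}\le1/2$, so that $\ep_i\to0$, and
\[
\iint_{(\partial E_i\cap B_2)^2\cap\{|x-\tilde x|<10\ep_i\}}|\nu(x)-\nu(\tilde x)|^2\le C\ep_i^{n+1}.
\]
Define the oscillation $\omega_i(x,R)\geq0$ by
\[
\omega_i(x,R)^2=\ep_i^{2-2n}\iint_{(\partial E_i\cap B_{R\ep_i}(x))^2}|\nu(p)-\nu(q)|^2 .
\]
Then $\int_{B_{3/2}}\omega_i(x,5)^2dx\le C\ep_i^3$. Let $\Pi_a=\{|y|<1/2\}\times\{a\}$. By Chebyshev's inequality, there is a set $A_i$, filling at least half of $\{|a|<1/2\}$, on which $\int_{\{|y|<1\}}\omega_i((y,a),5)^2dy\le C\ep_i^3$. Since $\omega_i(x,4)\le\omega_i(\tilde x,5)$ when $|x-\tilde x|\le\ep_i$, we get
\begin{equation}\label{eq:slice}
\int_{\Pi_a}\omega_i(\cdot,4)^2\le C\ep_i^3,\qquad\sup_{\Pi_a}\omega_i(\cdot,4)^2\le C\ep_i\qquad(a\in A_i).
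\end{equation}

\step2 We choose a slice. We claim that there are $a_i\in A_i$ and points $x_i^j\in\partial E_i\cap\Pi_{a_i}\cap\{|y|\le2L^2\}$, $j=1,2$, with
\begin{equation}\label{eq:tilt}
\ep_i^{1-n}\int_{\partial E_i\cap B_{4\ep_i}(x_i^j)}\big(1-(\nu\cdot\nu_j)^2\big)\to0 .
\end{equation}
Cover $\{L^2\tau_j\}\times\{|a|\le1/2\}$ by finitely many small open cubes centred on it and contained in $\{|y|\le2L^2\}$. Choose them so that each is mapped to $(-1,1)^n$ by a similarity after which \eqref{eq:flat} holds. Since $[\partial E_i]\to V$, the integral of $1-(\nu\cdot\nu_j)^2$ over the part of $\partial E_i$ in the doubled cubes tends to $0$. By Fubini's theorem and the upper area bound, \eqref{eq:tilt} then holds uniformly at the points of $\partial E_i$ in the cubes, after removing a set of area $o(1)$.

By the last part of Proposition \ref{prop:line}, the projection along $\nu_j$ of the remaining points covers the middle section of each cube up to a set of measure $o(1)$. This projection preserves $a$. So the remaining points meet $\Pi_a$ for all $|a|<1/2$ outside a set of measure $o(1)$, and the claim follows. Put $\Pi=\Pi_{a_i}$.

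\step3 We construct a level curve with bounded bending. Let $v_i$ be the convolution of $u_i$, at scale $\ep_i$, with a standard radial mollifier which is positive exactly on $B_1$. Let $x\in\Pi$ satisfy $|v_i(x)|<1/2$, and write $\omega=\omega_i(x,4)$. Both $E_i$ and its complement fill a definite fraction of $B_{b\ep_i}(x)$, for some $b=b(n)<1$. By the relative isoperimetric inequality, $\partial E_i$ has area at least $c\ep_i^{n-1}$ in this ball. So the definition of $\omega$ provides a unit vector $\bar\nu$ with
\begin{equation}\label{eq:nubar}
\ep_i^{1-n}\int_{\partial E_i\cap B_{4\ep_i}(x)}|\nu-\bar\nu|^2\le C\omega^2 .
\end{equation}
Since $Du_i=-2\nu\,\cH^{n-1}\llcorner\partial E_i$, the area bounds give
\[
\ep_iDv_i(x)=-b_0\bar\nu+O(\omega),\qquad\ep_i^2\,\partial_lDv_i(x)=b_l\bar\nu+O(\omega),\qquad c\le b_0\le C,\quad|b_l|\le C .
\]
By \eqref{eq:slice}, $\omega$ is small. Hence $\mathbf n_i=-Dv_i/|Dv_i|$ is defined at $x$, and $|D\mathbf n_i(x)|\le C\omega/\ep_i$. Using \eqref{eq:slice} again,
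\[
\int_{\Pi\cap\{|v_i|<1/2\}}|D\mathbf n_i|^2|Dv_i|\le C\ep_i^{-3}\int_\Pi\omega_i(\cdot,4)^2\le C .
\]
By the coarea formula and Sard's theorem, $v_i|_\Pi$ has a regular value in $(-1/2,1/2)$ whose level curve $\Gamma_i$ satisfies
\begin{equation}\label{eq:bend}
\int_{\Gamma_i}|D\mathbf n_i|^2\,d\cH^1\le C .
\end{equation}

\step4 We show that $\Gamma_i$ crosses itself. For $j=1,2$, pass to a subsequence along which the blow-up at $(x_i^j,\ep_i)$ converges, with limit varifold $V^j$ and limit set $E^j$. By Theorem \ref{thm:area}, \eqref{eq:nubar} also holds at $x=x_i^j$. Together with \eqref{eq:slice} and \eqref{eq:tilt}, it gives $D\chi_{E^j}=-\nu_j\|V^j\|$ in $B_4$, after possibly changing the sign of $\nu_j$. Since $0\in\spt V^j$, we conclude that $E^j=\{x\cdot\nu_j<0\}$ in $B_4$.

The rescaled $v_i$ therefore converge in $C^1(B_2)$ to the mollification of $-\operatorname{sign}(x\cdot\nu_j)$. As $\nu_j$ is parallel to $\Pi$, there is a point of $\Gamma_i$ within distance $\ep_i$ of $x_i^j$ at which $\mathbf n_i=\nu_j+o(1)$. Parametrise $\Gamma_i$ by arclength from this point, as $\gamma_j:[-L,L]\to\Pi$. This is possible because $\Gamma_i$ is a properly embedded curve in $\Pi$ and $L$ is small.

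By \eqref{eq:bend}, $|\mathbf n_i-\nu_j|\le C\sqrt L$ along $\gamma_j$ for large $i$. Since $\gamma_j'$ is orthogonal to $\mathbf n_i$ and parallel to $\Pi$, we get $|\gamma_j'-\tau_j|\le C\sqrt L$ for a suitable orientation. Thus
\[
\big|\gamma_1(t_1)-\gamma_2(t_2)-(t_1\tau_1-t_2\tau_2)\big|\le CL^{3/2}\qquad\text{on }[-L,L]^2 .
\]
For $L$ small, a degree argument gives a point where $\gamma_1(t_1)=\gamma_2(t_2)$. There $\mathbf n_i$ is within $C\sqrt L$ of both $\nu_1$ and $\nu_2$. This is impossible for small $L$, since $\nu_1\ne\pm\nu_2$.
\end{proof}

\subsection{Optimal regularity -- Proofs of Theorem \ref{thm:B} and Corollary \ref{cor}}

We use Wickramasekera's theorem in the form in which it is applied in \cite{TW,Gua}.

\begin{theorem}[{\cite[Theorem 18.1]{Wic}}]\label{thm:W}
Let $V$ be a stationary integral $(n-1)$-varifold in an open subset of $M^n$, $n\ge3$. Suppose that $\reg V$ is stable under compactly supported normal variations, and that no tangent cone of $V$ is supported on three or more half-hyperplanes with a common boundary. Then $\sing V$ is empty if $n\le7$, discrete if $n=8$, and of Hausdorff dimension at most $n-8$ in general.
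\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:B}]
\step1 We show that $\reg V$ has index at most $\p$. The computation is the one of Le \cite{Le} and Gaspar \cite{Gas} for the Allen--Cahn energy. Let $X$ be a smooth field on $M$, and let $Y=\eta(z)X$ for a cutoff $\eta$ equal to $1$ near $0$. Let $J_t$ be the Jacobian of $\psi_X^t$, and let $b_t=|(d\psi_X^t)^{-T}\nu|$, where $\nu$ is the normal of $V$. Changing variables in $\mathcal E_Y$, differentiating, and using Proposition \ref{prop:limit}(a), we obtain
\[
\lim_i\mathcal E_{Y,i}''(0)=\frac{d^2}{dt^2}\Big|_{t=0}\int\frac{1+b_t^2}2J_t\,d\|V\| .
\]
The mass of $(\psi_X^t)_\#V$ is $\int b_tJ_t\,d\|V\|$. Moreover $\frac12(1+b_t^2)-b_t=\frac12(b_t-1)^2$ and $b_t=1-t\langle\nabla_\nu X,\nu\rangle+O(t^2)$. Hence
\begin{equation}\label{eq:Le}
\lim_i\mathcal E_{Y,i}''(0)=\delta^2V(X)+\int\langle\nabla_\nu X,\nu\rangle^2\,d\|V\| .
\end{equation}

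Suppose that $\delta^2V$ is negative definite on a $(\p+1)$-dimensional space of compactly supported normal fields on $\reg V$. Extend these fields by parallel transport along normal geodesics, and cut them off in a thin tubular neighbourhood. The last term in \eqref{eq:Le} then vanishes. Pointwise convergence of quadratic forms is uniform on the unit sphere of a finite-dimensional space. So, by \eqref{eq:second}, $I$ is negative definite on this space for large $i$, a contradiction.

\step2 Let $q\in\sing V$. Then $\reg V$ is stable in some ball about $q$. Otherwise, since compact subsets of $\reg V$ stay away from $q$, we could successively choose $\p+1$ destabilising fields with disjoint supports. Every tangent cone of $V$ is the limit of a blow-up sequence. Thus Proposition \ref{prop:junction} allows us to apply Theorem \ref{thm:W} in this ball, which gives the size of $\sing V$.

Let the $\Sigma_k$ be the closures of the components of $\reg V$. By the constancy theorem, $V=\sum_kn_k[\Sigma_k]$. Since $\cH^{n-3}(\sing V)=0$, a cutoff argument shows that each $[\Sigma_k]$ is stationary. Its area is then bounded below by monotonicity, so there are finitely many of them. They are disjoint by Ilmanen's maximum principle \cite{Ilm}, which states that stationary integral hypersurfaces whose supports meet in an $\cH^{n-3}$-null set do not meet at all. Their indices add up to at most $\p$ by Step 1.
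\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite{CFS}, in the form of \cite[Theorem 1.1]{F}, for $s$ close to $1$ there is an $s$-minimal set $E^s_\p$ of index at most $\p$ with $\Per_s(E_\p^s)=l_s(\p,M)\le C\p^{s/n}/(1-s)$. Its singular set is empty for $n\le4$ and has dimension at most $n-5$ otherwise. Apply Theorems \ref{thm:A} and \ref{thm:B} along a sequence $s_i\to1$ which realises the lower limit defining $l_1(\p,M)$.
\end{proof}

\section{A singular limit with bounded index -- Proof of Proposition \ref{prop:cross}}

\begin{proof}[Proof of Proposition \ref{prop:cross}]
We have $\partial E=\Sigma_1\cup\Sigma_2$, where $\Sigma_j=\{\sin x_j=0\}$ consists of two parallel flat tori. The singular set $S=\Sigma_1\cap\Sigma_2$ has positive and finite $\cH^{n-2}$-measure. Since $E$ has finite perimeter, $\sg\Per_s(E)$ is bounded.

\step1 On the flat torus, the derivation of \eqref{eq:Fep} and the convergence of $F_\ep'(0)$ and $F_\ep''(0)$ are valid for every smooth field $X$. The kernel $K_\ep$ is a function of $x-y$ which is even in each coordinate. So $H_\ep$ is odd under the reflections across $\Sigma_1$ and $\Sigma_2$, and it vanishes on $\partial E$. Hence $E$ is $s$-minimal. Moreover, $\nabla H_\ep(x)=2\int_{\partial E}K_\ep(x,y)\nu(y)$ is normal to $\partial E$.

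On $\Sigma_j$, write $\nu=\varsigma e_j$ with $\varsigma=\pm1$, and put $f=X\cdot e_j$. After symmetrisation, \eqref{eq:Fep} becomes
\begin{equation}\label{eq:cross}
F_\ep''(0)=2\sum_{j=1}^2\iint_{\Sigma_j\times\Sigma_j}\varsigma(x)\varsigma(y)\,(f(x)-f(y))^2K_\ep-8\iint_{\Sigma_1\times\Sigma_2}\varsigma(x)\varsigma(y)f(x)f(y)K_\ep .
\end{equation}

\step2 Let $\|f\|^2$ be the sum, over the four tori $T$, of $\sum_k(1+|k|^2)^{(1+s)/2}|\widehat{f|_T}(k)|^2$. For $x\in T$, let $x^*\in T$ be a nearest point of $S$, and let $\delta(x)=|x-x^*|$. The fractional Hardy and trace inequalities give
\begin{equation}\label{eq:hardy}
\int_T\frac{|f(x)-f(x^*)|^2}{\delta(x)^{1+s}}+\iint_{(S\cap T)^2}\frac{|f(x)-f(y)|^2}{|x-y|^{n-2+s}}\le C\|f\|^2 ,
\end{equation}
where $f$ stands for $f|_T$. The constant is independent of $s$, since $(1+s)/2\in[7/8,1]$.

We claim that replacing $\varsigma(x)\varsigma(y)$ by $1$ for pairs in the same torus, and discarding all other pairs, changes \eqref{eq:cross} by at most $C\|f\|^2$. There are three cases.
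\begin{itemize}
\item Pairs in two parallel tori contribute at most $C\|f\|_{L^2}^2$.
\item Pairs in one torus with $\varsigma(x)\ne\varsigma(y)$ satisfy $|x-y|\ge c(\delta(x)+\delta(y)+|x^*-y^*|)$. Split $f(x)-f(y)$ by inserting $f(x^*)$ and $f(y^*)$. Over such pairs, the integral of $K$ in $y$ is at most $C\delta(x)^{-1-s}$, and its integral in the two variables normal to $S$ is at most $C|x^*-y^*|^{2-n-s}$. So \eqref{eq:hardy} applies.
\item In the last term of \eqref{eq:cross}, the reflection $x_2\mapsto-x_2$ fixes $\Sigma_2$ pointwise and reverses $\varsigma$ on $\Sigma_1$. We may thus replace $f|_{\Sigma_1}$ by its odd part in $x_2$, and likewise $f|_{\Sigma_2}$ by its odd part in $x_1$. Here $|x-y|\ge\max\{\delta(x),\delta(y)\}$, so the term is at most $C\int_{\partial E}|f^{\rm odd}|^2\delta^{-1-s}$. Since $f^{\rm odd}=0$ on $S$, \eqref{eq:hardy} applies again.
\end{itemize}

\step3 Suppose that $f$ has zero mean on each of the four tori. For $k\ne0$,
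\[
\int_{\{h\in\R^{n-1}:\,|h|<1/|k|\}}\frac{(k\cdot h)^2}{|h|^{n+s}}\,dh=\frac{c_n}\sg|k|^{1+s}.
\]
Letting $\ep\to0$ and using Plancherel's identity, we obtain
\[
I(X)\ge2\sum_T\iint_{T\times T}(f(x)-f(y))^2K-C\|f\|^2\ge\Big(\frac c\sg-C\Big)\|f\|^2\ge0
\]
for small $\sg$. Thus $I$ is nonnegative on a subspace of codimension at most four, and the index is at most $4$. The constant sequence $E_i=E$ has limit $[\partial E]$, which is singular along $S$.
\end{proof}

\end{document}
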